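\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\I}{\mathcal I}
\newcommand{\M}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Bx}{\mathrm{Box}}
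\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\title{Coulomb branches are Gorenstein over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the torus-equivariant Coulomb branch algebra of any connected reductive group and any representation, taken with integer coefficients, is a Frobenius extension of a polynomial ring. This holds both in homology and in $K$-theory. It follows that homological Coulomb branches are Gorenstein, and in particular Cohen--Macaulay, in every characteristic which is not a torsion prime of the gauge group. For quiver gauge theories no prime is excluded. In the same generality, we prove cohomology vanishing on the partial resolutions defined by flavor symmetries. The proof uses a degeneration to a toric face ring, with the Demazure operator of the longest element taking the place of averaging over the Weyl group.
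\end{abstract}

\maketitle

\section{Main results}

\subsection{}\label{ss:setup}
Let $G$ be a complex connected reductive group of rank $n\ge1$, with maximal torus $T$ and Weyl group $W$, and let $N$ be a finite-dimensional representation of $G$. Write $X$ and $Y$ for the lattices of characters and cocharacters of $T$. Put $\cO=\C[[z]]$, $\cK=\C((z))$ and $\Gr=G_\cK/G_\cO$. Braverman, Finkelberg and Nakajima \cite{BFN} attach to these data the space
\[
\cR=\{(gG_\cO,v)\in\Gr\times N_\cO \;:\; v\in gN_\cO\}.
\]
Its $G$-equivariant Borel--Moore homology with complex coefficients is a commutative algebra under convolution, and the spectrum of this algebra is the \emph{Coulomb branch}. There is a parallel construction in $K$-theory.

We treat the two cases together, and with integer coefficients. For a variety $Z$ with an action of a group $\Gamma$, let $h^\Gamma(Z)$ denote either its equivariant Borel--Moore homology over $\Z$ or the Grothendieck group of equivariant coherent sheaves. For $\cR$, these groups are defined through finite-dimensional approximations, as in \cite[\S2]{BFN}. Set $S=h^T(\pt)$. Thus $S=\Sym_\Z X$ in homology and $S=\Z[X]$ in $K$-theory.

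\begin{Definition}
The \emph{integral Coulomb algebra} of $(G,N)$ is the $S$-module $\A=h^T(\cR)$.
\end{Definition}

The complexification of $\A$ is the base change to $S\otimes\C$ of the convolution algebra above. We check in Proposition \ref{prop:ring} that $\A$ is a subring of its complexification. Our main result is the following.

\begin{Theorem}\label{thm:main}
For every pair $(G,N)$, there exist $\Theta_1,\dots,\Theta_n\in\A$, algebraically independent over $S$, with the following properties.

\textup{(i)} The algebra $\A$ is a free module of finite rank over $P=S[\Theta_1,\dots,\Theta_n]$.

\textup{(ii)} There is a $P$-linear map $\tau:\A\to P$ for which the pairing $(a,b)\mapsto\tau(ab)$ is perfect.
\end{Theorem}

\begin{Corollary}\label{cor:T}
The morphism $\Spec\A\to\Spec S$ is flat with Gorenstein fibers. The ring $\A$ is Gorenstein, and so is $\A\otimes k$ for every field $k$.
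\end{Corollary}

\begin{Remark}
The elements $\Theta_i$ are sums of monopole operators whose leading terms are given explicitly in \eqref{eq:theta}. The proof also gives the leading terms of a basis of $\A$ over $P$. We do not assume that the Coulomb branch is conical.
\end{Remark}

\subsection{The Coulomb branch modulo $p$}\label{ss:modp}
To pass from $T$ to $G$ we fix a coefficient ring $\Lambda$. In homology, let $\Lambda\subseteq\Q$ be obtained from $\Z$ by inverting the torsion primes of $G$. In $K$-theory, assume that $[G,G]$ is simply connected and let $\Lambda=\Z$. These conventions apply only to statements about $G$-equivariant groups. If $G$ is a product of general linear, special linear and symplectic groups, then $\Lambda=\Z$ in both theories.

Put $S_\Lambda=S\otimes\Lambda$ and $R=h^G(\pt)\otimes\Lambda$. It is known that $R=S_\Lambda^W$, that $S_\Lambda$ is free of rank $|W|$ over $R$, and that
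\begin{equation}\label{eq:kunneth}
S_\Lambda\otimes_R\big(h^G(Z)\otimes\Lambda\big)\;\cong\; h^T(Z)\otimes\Lambda
\end{equation}
for every $G$-variety $Z$. See \cite{Dem}, \cite{HoS} for homology and \cite{Ste}, \cite{Mer} for $K$-theory. The same statements hold for the Levi subgroups of $G$.

Let $\A_G=h^G(\cR)\otimes\Lambda$. Since $\A$ is free over $S$, the isomorphism \eqref{eq:kunneth} shows that $\A_G$ is flat over $R$. Hence $\A_G$ is the ring of $W$-invariants in $\A\otimes\Lambda=S_\Lambda\otimes_R\A_G$. For a field $k$ which is a $\Lambda$-algebra, set $\M_k=\Spec(\A_G\otimes k)$. Then $\M_\C$ is the usual Coulomb branch.

\begin{Corollary}\label{cor:G}
For every such field $k$, the scheme $\M_k$ is Gorenstein of dimension $2n$, and the morphism $\M_k\to\Spec(R\otimes k)$ is flat with Gorenstein fibers. In particular, the Coulomb branch of any quiver gauge theory is Gorenstein in every characteristic.
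\end{Corollary}

Hanany and Sperling \cite{HS} conjectured that Coulomb branches are Cohen--Macaulay. Corollaries \ref{cor:T} and \ref{cor:G} establish the characteristic-free form of this conjecture. The closest earlier results are the following.
\begin{enumerate}
\item The variety $\M_\C$ is normal \cite{BFN}. In the homological case it has symplectic singularities, by Weekes \cite{Wee} for most quiver gauge theories and by Bellamy \cite{Bel} in general. It is therefore Gorenstein \cite{Bea}, which settles the conjecture over $\C$. This argument uses resolution of singularities, and it carries over to characteristic $p$ only outside an unspecified finite set of primes.
\item Webster \cite[Proposition 3.3]{Web1} constructed a Frobenius splitting of the Coulomb branch from a $W$-equivariant splitting of $S\otimes k$, which he obtains by averaging over $W$. His description of homological and $K$-theoretic Coulomb branches by blow-ups \cite{Web2} likewise assumes that the characteristic is prime to $|W|$. For $GL_n$, this excludes all $p\le n$.
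\item Some examples are understood at small primes for other reasons. For $N=0$ one obtains a flat group scheme, see \cite{YZ}. The symmetric powers of the plane, which are Coulomb branches of the Jordan quiver, are Cohen--Macaulay over every field, see \cite{BM}.
\end{enumerate}
We know of no earlier result on the Cohen--Macaulay property of general Coulomb branches at primes dividing $|W|$. As a by-product, we also obtain Frobenius splittings at such primes.

\begin{Corollary}\label{cor:split}
Let $k$ be algebraically closed of any characteristic $p>0$. In homology, assume that $G$ is a product of general linear groups. In $K$-theory, assume that $[G,G]$ is simply connected. Then $\M_k$ is Frobenius split.
\end{Corollary}

\begin{Remark}
Normality does not survive reduction modulo $p$ in general. If $G=\C^*$ acts on $N=\C$ with weight $p$, then in homology $\A=\Z[w,x,y]/(xy-(pw)^p)$, and $\M_k$ is given by $xy=0$ in characteristic $p$. Thus Corollary \ref{cor:G} cannot be strengthened to $F$-regularity or $F$-rationality in this generality.
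\end{Remark}

\subsection{Partial resolutions}
Let $\nu$ be a nontrivial character of $G$. The function $z^\lambda\mapsto\langle\nu,\lambda\rangle$ is constant on each connected component of $\Gr$, so it defines a grading $\A=\bigoplus_{d\in\Z}\A_d$. For a commutative $S$-algebra $S'$, put
\[
\M^\nu_{S'}=\Proj\Big(\bigoplus_{d\ge0}\A_d\otimes_SS'\Big).
\]

\begin{Theorem}\label{thm:van}
\textup{(i)} For every $S'$ and every $d\ge0$, we have
\[
H^0(\M^\nu_{S'},\cO(d))=\A_d\otimes_SS',\qquad H^i(\M^\nu_{S'},\cO(d))=0\quad\text{for } i>0.
\]

\textup{(ii)} The morphism $\M^\nu_S\to\Spec S$ is flat with Gorenstein fibers.

Both statements remain true with $(\A,S)$ replaced by $(\A_G,R)$.
\end{Theorem}

Suppose that $G'=\ker\nu$ is connected, so that $G$ is an extension of a flavor group $\C^*$ by the gauge group $G'$. If we use $\A_G$ and change the base from $R$ to $h^{G'}(\pt)\otimes\C$, we obtain the partial resolution of the Coulomb branch of $(G',N)$ studied in \cite{BFN2}. Theorem \ref{thm:van} does not require this partial resolution to be smooth, and it includes the case $d=0$.

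\subsection{Outline}
In Section \ref{sec:deg} we degenerate $\A$ to a ring built from a toric face ring and from the groups $h^T(G/P)$ of partial flag varieties. This is a further degeneration of the one in \cite[\S6]{BFN}. The fan involved refines the one used in \cite{HS} to study Hilbert series. In Section \ref{sec:dual} we prove a duality statement for each of the two ingredients, and in Section \ref{sec:proofs} we combine them to prove the results above. The idea of reaching invariants over $\Z$ through a face ring, with bases governed by descent sets, goes back to Garsia and Stanton \cite{GS}; see also \cite{BM}.

\section{Degeneration to a toric face ring}\label{sec:deg}

\subsection{Localization}
Fix a set $\Pi$ of simple roots, and let $Y^+$ be the set of dominant cocharacters. For $\lambda\in Y^+$, let $P_\lambda\subseteq G$ be the stabilizer of $z^\lambda\in\Gr$, and let $W_\lambda$ be the stabilizer of $\lambda$ in $W$. The groups $P_\lambda$ contain a common Borel subgroup $B\supseteq T$. The orbit $\Gr^\lambda=G_\cO z^\lambda$ is an affine bundle over $G/P_\lambda$. Put
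\[
E=h^T(G/B),\qquad E_\lambda=h^T(G/P_\lambda).
\]
We regard $E_\lambda$ as a subring of $E$ by pullback. An element $f\in E$ is determined by its restrictions $f(w)\in S$ to the fixed points $wB$.

Let $\cT=\{(gG_\cO,v): v\in gN_\cO\}$, a vector bundle of infinite rank over $\Gr$. Over each $G_\cO$-orbit, $\cR$ is a subbundle of $\cT$ of finite corank. For a closed finite union $Z\subseteq\Gr$ of such orbits, write $\A_Z=h^T(\cR|_Z)$. The Iwahori orbits pave $Z$ by affine spaces, one for each fixed point $z^\mu\in Z$. By the cellular fibration lemma \cite[\S5.5]{CG} and its counterpart in homology, $\A_Z$ is free over $S$ with a basis indexed by these points. The free $S$-module $\A$ is the union of the $\A_Z$. If $\Gr^\lambda$ is open in $Z$, restriction gives an exact sequence
\begin{equation}\label{eq:ses}
0\longrightarrow\A_{Z\setminus\Gr^\lambda}\longrightarrow\A_Z\longrightarrow E_\lambda\longrightarrow0.
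\end{equation}

Let $L$ be the field of fractions of $S$. By the localization theorem, $h^T(\Gr)$ embeds in the group algebra $L[Y]=\bigoplus_\mu Lz^\mu$, where $z^\mu$ also denotes the class of the fixed point. Direct image under $\cR\hookrightarrow\cT$, followed by the Thom isomorphism, gives a $W$-equivariant map
\[
\iota:\A\longrightarrow h^T(\Gr)\subseteq L[Y].
\]
For $\chi\in X$, write $\eu(\chi)=\chi$ in homology and $\eu(\chi)=1-e^{-\chi}$ in $K$-theory. For $\mu\in Y$, set
\begin{equation}\label{eq:c}
c_\mu=\prod_{\langle\chi,\mu\rangle<0}\eu(\chi)^{-\langle\chi,\mu\rangle}\cdot\prod_{\langle\alpha,\mu\rangle>0}\eu(\alpha)^{-\langle\alpha,\mu\rangle}\;\in L^\times,
\end{equation}
where $\chi$ runs over the weights of $N$, with multiplicity, and $\alpha$ runs over the roots.

\begin{Lemma}\label{lem:lead}
Let $a\in\A_Z$. Then $\iota(a)$ involves only those $z^\mu$ which lie in $Z$. If $\Gr^\lambda$ is open in $Z$ and $f\in E_\lambda$ is the image of $a$, then the coefficient of $z^{w\lambda}$ in $\iota(a)$ is $c_{w\lambda}f(w)$. In particular, $\iota$ is injective.
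\end{Lemma}

\begin{proof}
The first assertion is clear. The coefficient at $\mu=w\lambda$ can be computed on the smooth open subset $\Gr^\lambda$. There $\iota(a)$ is the product of $f$ with the Euler class of $\cT/\cR$. The fiber of this bundle at $z^\mu$ is $z^\mu N_\cO/(z^\mu N_\cO\cap N_\cO)$, and its Euler class is the first product in \eqref{eq:c}. The localization formula divides by the Euler class of the tangent space $\mathfrak g_\cO/(\mathfrak g_\cO\cap\mathrm{Ad}(z^\mu)\mathfrak g_\cO)$, which gives the second product. Injectivity follows by induction on the number of orbits in $Z$, using \eqref{eq:ses}.
\end{proof}

From now on we identify $\A$ with its image under $\iota$. We use two known facts.
\begin{enumerate}
\item[(a)] After tensoring with $\C$, the image of $\iota$ is closed under multiplication, and the induced product is the $S$-linear extension of convolution. See \cite[\S5]{BFN}, and also \cite{Tel}, \cite{Web2} for $K$-theory.
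\item[(b)] The module $h^T(\Gr)$ is a subring of $L[Y]$. This is the Pontryagin product: $\Gr$ is equivariantly homeomorphic to the group of based polynomial loops in a maximal compact subgroup of $G$, and the group law restricts to addition on the set $Y$ of fixed points. See \cite{YZ}, \cite{LSS}.
\end{enumerate}

\begin{Proposition}\label{prop:ring}
The module $\A$ is a subring of $L[Y]$.
\end{Proposition}

\begin{proof}
As in \cite{Tel}, we add a mass parameter. Let $\C^*$ act on $N$ by scaling and trivially on $\Gr$, and let $\eta$ be its standard character. Put $\tilde S=h^{T\times\C^*}(\pt)$, and consider
\[
\tilde\A=h^{T\times\C^*}(\cR)\;\subseteq\;\tilde H=\tilde S\otimes_Sh^T(\Gr).
\]
In the bases indexed by Iwahori orbits this inclusion is triangular. Its diagonal entries are Euler classes of fibers of $\cT/\cR$, so they divide powers of $\delta=\prod_\chi\eu(\chi+\eta)$. Hence $\tilde\A[\delta^{-1}]=\tilde H[\delta^{-1}]$, which is a ring by (b). Also $\tilde\A\otimes\C$ is a ring, by (a) for the group $G\times\C^*$, restricted to the components lying over $\Gr\times\{0\}$.

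Thus, for $a,b\in\tilde\A$, the coordinates of $ab$ in a basis of $\tilde\A$ lie both in $\tilde S[\delta^{-1}]$ and in $\tilde S\otimes\C$. Since $\delta$ is nonzero modulo every prime number, they lie in $\tilde S$ by Gauss's lemma. So $\tilde\A$ is a ring. Finally, $\A$ is the image of $\tilde\A$ under the ring homomorphism $\tilde H\to h^T(\Gr)$ which forgets the action of $\C^*$.
\end{proof}

\subsection{The fan}\label{ss:fan}
Let $V=Y\otimes\mathbb R$. Choose a finite $W$-stable set $\Psi\subseteq X\setminus\{0\}$ which spans $V^*$ and contains the roots, the nonzero weights of $N$, and the character $\nu$ if one is given. The hyperplanes $\beta=0$, for $\beta\in\Psi$, cut $V$ into a complete fan of pointed cones. This fan is projective, because its maximal cones are the domains of linearity of the convex function $\sum_{\beta\in\Psi}|\beta|$.

Let $\Sigma$ be its barycentric subdivision, where the barycenter of a cone is the sum of the primitive generators of its rays. Then $\Sigma$ is a $W$-stable simplicial fan. We give a ray of $\Sigma$ the \emph{color} $i$ if it passes through the barycenter of an $i$-dimensional cone. Each maximal cone of $\Sigma$ has exactly one ray of each color $1,\dots,n$.

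The fan $\Sigma$ is obtained by a sequence of star subdivisions, so it is again projective \cite[\S11.1]{CLS}. This means that there is a function $\phi:V\to\mathbb R$, integer valued on $Y$, together with linear forms $\phi_\sigma$ indexed by the maximal cones, such that
\begin{equation}\label{eq:phi}
\phi=\max_\sigma\phi_\sigma,\qquad \sigma=\{v\in V:\phi(v)=\phi_\sigma(v)\}.
\end{equation}
After summing over $W$ and adding a large multiple of $\sum|\beta|$, we may assume that $\phi$ is $W$-invariant and positive on $V\setminus\{0\}$. By \eqref{eq:phi},
\begin{equation}\label{eq:convex}
\phi(\mu_1+\dots+\mu_r)\le\phi(\mu_1)+\dots+\phi(\mu_r),
\end{equation}
with equality if and only if the $\mu_i$ lie in a common cone of $\Sigma$. In case of equality, every maximal cone which contains the sum contains all the $\mu_i$.

Fix an integer $m>0$ such that each ray of $\Sigma$ contains a vector $v\in Y$ with $\phi(v)=m$. We call these vectors \emph{marked}.

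\begin{Definition}
The \emph{toric face ring} $\Z[\Sigma]$, see \cite{Sta}, has basis $x^\mu$, $\mu\in Y$. The product $x^\mu x^{\mu'}$ equals $x^{\mu+\mu'}$ if $\mu$ and $\mu'$ lie in a common cone of $\Sigma$, and equals $0$ otherwise. We grade this ring by $\deg x^\mu=\phi(\mu)$.
\end{Definition}

\subsection{The associated graded ring}
Suppose that $\Gr^\mu$ lies in the boundary of $\Gr^\lambda$. Then $\mu$ is a convex combination of points of $W\lambda$, at least two of which occur with positive coefficient. Distinct points of $W\lambda$ do not lie in a common closed Weyl chamber, so \eqref{eq:convex} gives $\phi(\mu)<\phi(\lambda)$. Consequently
\[
Z_j=\bigcup_{\phi(\lambda)\le j}\Gr^\lambda
\]
is a closed finite union of orbits, in which the orbits with $\phi(\lambda)=j$ are open. Put $F_j\A=\A_{Z_j}$. This filtration is exhaustive, with $F_{-1}\A=0$ and $F_0\A=S$.

\begin{Proposition}\label{prop:gr}
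The filtration $F$ is multiplicative, and there is an isomorphism of graded $S$-algebras
\[
\gr\A\;\cong\;\bigoplus_{\lambda\in Y^+}E_\lambda\,x^\lambda\;\subseteq\;E\otimes\Z[\Sigma].
\]
\end{Proposition}

\begin{proof}
The isomorphism of $S$-modules comes from \eqref{eq:ses}. Filter $L[Y]$ by the spans of the $z^\mu$ with $\phi(\mu)\le j$. By \eqref{eq:convex}, this filtration is multiplicative and its associated graded ring is $L\otimes\Z[\Sigma]$. By Lemma \ref{lem:lead}, it induces the filtration $F$ on $\A$. So $F$ is multiplicative, and $\gr\A$ is a subring of $L\otimes\Z[\Sigma]$.

The exponents in \eqref{eq:c} are linear in $\mu$ on each cone of $\Sigma$. Therefore $c_\mu x^\mu\mapsto x^\mu$ defines an automorphism of the $L$-algebra $L\otimes\Z[\Sigma]$. After applying it, the element $f\in E_\lambda$ of $\gr\A$ becomes
\[
[f,\lambda]=\sum_{w\in W/W_\lambda}f(w)\,x^{w\lambda}.
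\]
Consider a product $[f,\lambda]\,[f',\lambda']$. A term $x^{w\lambda}x^{w'\lambda'}$ is nonzero only if $w\lambda$ and $w'\lambda'$ lie in a common cone. Such a cone lies in a closed Weyl chamber. Hence $(w\lambda,w'\lambda')=(u\lambda,u\lambda')$ for some $u\in W$, and $\lambda,\lambda'$ lie in a common cone. When $\lambda$ and $\lambda'$ do lie in a common cone, the pairs $(u\lambda,u\lambda')$ are indexed by $W/(W_\lambda\cap W_{\lambda'})=W/W_{\lambda+\lambda'}$, and the product is $[ff',\lambda+\lambda']$. Otherwise the product is zero. This is the multiplication rule in $E\otimes\Z[\Sigma]$.
\end{proof}

\section{Two dualities}\label{sec:dual}

\subsection{Half-open cones}\label{ss:cones}
Let $\Xi\subseteq\Psi$ be a linearly independent subset, and put
\[
C=\{v\in V:\beta(v)\ge0\text{ for all }\beta\in\Xi\}.
\]
This is a union of maximal cones of $\Sigma$. Let $\Z[C]\subseteq\Z[\Sigma]$ be the subring spanned by the $x^\lambda$ with $\lambda\in C\cap Y$. For $D\subseteq\Xi$, let $I_D\subseteq\Z[C]$ be the ideal spanned by those $x^\lambda$ for which $\beta(\lambda)>0$ for all $\beta\in D$. Define
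\begin{equation}\label{eq:theta}
\theta_i=\sum_v x^v\qquad(1\le i\le n),
\end{equation}
where $v$ runs over the marked vectors of color $i$ in $C$. The polynomial ring $Q=\Z[t_1,\dots,t_n]$, graded by $\deg t_i=m$, acts on each $I_D$ through $t_i\mapsto\theta_i$.

We will show that $I_D$ and $I_{\Xi\setminus D}$ are dual free $Q$-modules. Over a field, statements of this kind belong to the theory of canonical modules of toric face rings \cite{IR}. We give a direct proof over $\Z$, using half-open decompositions as in \cite{KV}.

Choose $q\in V$, outside the linear span of every nonmaximal cone of $\Sigma$, such that $\beta(q)<0$ for $\beta\in D$ and $\beta(q)>0$ for $\beta\in\Xi\setminus D$. This is possible because $\Xi$ is linearly independent. Let $\sigma$ be a maximal cone, with marked vectors $v_1,\dots,v_n$ ordered by color. Write $q=\sum q_iv_i$; all the $q_i$ are nonzero. Set
\begin{align*}
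\sigma^q&=\Big\{\sum a_iv_i\;:\;a_i\ge0\text{ if }q_i>0,\quad a_i>0\text{ if }q_i<0\Big\},\\
\Bx^q_\sigma&=Y\cap\Big\{\sum a_iv_i\;:\;a_i\in[0,1)\text{ if }q_i>0,\quad a_i\in(0,1]\text{ if }q_i<0\Big\}.
\end{align*}
A point $\lambda$ lies in $\sigma^q$ if and only if $\lambda+\epsilon q$ is interior to $\sigma$ for all small $\epsilon>0$. Similarly, $x^\lambda\in I_D$ if and only if $\lambda+\epsilon q$ is interior to $C$ for all small $\epsilon>0$. So the sets $\sigma^q\cap Y$, for $\sigma\subseteq C$, partition the monomial basis of $I_D$. Evaluating \eqref{eq:phi} at $\lambda$ and at $\lambda+\epsilon q$, we see that for distinct maximal cones $\sigma$ and $\rho$,
\begin{equation}\label{eq:order}
\sigma^q\cap\rho\neq\emptyset\quad\Longrightarrow\quad\phi_\sigma(q)>\phi_\rho(q).
\end{equation}

Let $M_\sigma$ be the $\Z[C]$-module with basis $x^\lambda$, $\lambda\in\sigma^q\cap Y$, on which $x^\mu$ acts by translation if $\mu\in\sigma$ and by zero otherwise.

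\begin{Lemma}\label{lem:shell}
The $\Z[C]$-module $I_D$ has a filtration by monomial submodules whose successive quotients are the $M_\sigma$, for $\sigma\subseteq C$. It is free over $Q$, with basis the $x^b$ for $b\in\bigcup_{\sigma\subseteq C}\Bx^q_\sigma$.
\end{Lemma}

\begin{proof}
Let $\lambda\in\sigma^q\cap Y$ and $\mu\in C\cap Y$. If $\mu\in\sigma$, then $\lambda+\mu\in\sigma^q$. Suppose that $\mu\notin\sigma$ and $x^\mu x^\lambda\neq0$, and let $\rho$ be the maximal cone with $\lambda+\mu\in\rho^q$. By the equality case of \eqref{eq:convex}, $\rho$ contains $\lambda$ and $\mu$. So $\rho\neq\sigma$, and $\phi_\rho(q)<\phi_\sigma(q)$ by \eqref{eq:order}. Listing the maximal cones of $C$ in nondecreasing order of $\phi_\sigma(q)$ therefore gives the required filtration.

On $M_\sigma$, the variable $t_i$ acts as $x^{v_i}$. Each point of $\sigma^q\cap Y$ is uniquely the sum of a point of $\Bx^q_\sigma$ and a nonnegative integer combination of the $v_i$. This proves the second assertion.
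\end{proof}

Orient $V$, and let $\sgn(\sigma)=\pm1$ be the orientation of the basis $v_1,\dots,v_n$ of marked vectors of $\sigma$. Two maximal cones with a common facet have opposite signs. Define a $\Z$-linear map $\tr:I_\Xi\to Q$ as follows. If $\lambda=\sum a_iv_i$, where the $v_i$ are the marked vectors of a maximal cone $\sigma$ and all the $a_i$ are positive integers, put
\[
\tr(x^\lambda)=\sgn(\sigma)\,t_1^{a_1-1}\cdots t_n^{a_n-1}.
\]
For all other $\lambda$, put $\tr(x^\lambda)=0$. This map is homogeneous of degree $-nm$.

\begin{Proposition}\label{prop:cones}
The map $\tr$ is $Q$-linear. For every $D\subseteq\Xi$, the pairing
\[
I_D\times I_{\Xi\setminus D}\longrightarrow Q,\qquad(f,g)\longmapsto\tr(fg)
\]
is perfect.
\end{Proposition}

\begin{proof}
We first check that $\tr(\theta_ix^\lambda)=t_i\tr(x^\lambda)$ for $x^\lambda\in I_\Xi$. Let $\gamma$ be the smallest cone containing $\lambda$. If $\gamma$ has a marked vector $v$ of color $i$, then $\theta_ix^\lambda=x^{\lambda+v}$, and the identity follows from the definition. Suppose that it has none, so that $\tr(x^\lambda)=0$. All terms of $\theta_ix^\lambda$ have trace zero unless $\dim\gamma=n-1$. In that case both maximal cones containing $\gamma$ lie in $C$, since $\lambda$ is interior to $C$. Then $\theta_ix^\lambda$ has exactly two terms, and their traces are opposite.

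Next, note that $I_DI_{\Xi\setminus D}\subseteq I_\Xi$, so the pairing is defined. Apply Lemma \ref{lem:shell} to $I_D$ with the vector $q$, and to $I_{\Xi\setminus D}$ with the vector $-q$. Let $b\in\Bx^q_\sigma$ and $b'\in\Bx^{-q}_\rho$, and suppose that $\tr(x^bx^{b'})\ne0$. Then $b$ and $b'$ lie in a common maximal cone $\pi$. By \eqref{eq:order} for $q$ and for $-q$,
\[
\phi_\sigma(q)\ge\phi_\pi(q)\ge\phi_\rho(q),
\]
and both inequalities are equalities only if $\sigma=\pi=\rho$. So the matrix of the pairing is block triangular, with one diagonal block for each $\sigma$.

Now let $\rho=\sigma$. The coordinates of $b+b'$ in the basis $v_1,\dots,v_n$ lie in the open interval $(0,2)$. Hence $\tr(x^bx^{b'})$ equals $\sgn(\sigma)$ if $b+b'=v_1+\dots+v_n$, and equals $0$ otherwise. Since $b\mapsto v_1+\dots+v_n-b$ is a bijection from $\Bx^q_\sigma$ to $\Bx^{-q}_\sigma$, each diagonal block is a permutation matrix up to sign.
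\end{proof}

\subsection{The Demazure operator}
For $J\subseteq\Pi$, let $P_J\supseteq B$ be the corresponding parabolic subgroup, and put $E_J=h^T(G/P_J)\subseteq E$. Thus $E_\lambda=E_J$ for $J=\{\alpha\in\Pi:\langle\alpha,\lambda\rangle=0\}$. For $w\in W$, let
\[
D(w)=\{\alpha\in\Pi:\ell(ws_\alpha)<\ell(w)\}.
\]
Let $\xi_w\in E$ be the fundamental class, or the class of the structure sheaf, of the opposite Schubert variety indexed by $w$, which has codimension $\ell(w)$. We use two standard facts, both valid over $\Z$; see \cite{KK1}, \cite{KK2}. First, the $\xi_w$ with $D(w)\cap J=\emptyset$ form an $S$-basis of $E_J$. Second, multiplication followed by direct image to a point is a perfect pairing $E\times E\to S$.

In homology, let $\partial:E\to S$ be the direct image to a point. Up to an overall sign, it is given by the formula for the Demazure operator of the longest element \cite{Dem}:
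\[
\partial(f)=\Big(\prod_{\alpha>0}\alpha\Big)^{-1}\sum_{w\in W}(-1)^{\ell(w)}f(w).
\]
In $K$-theory, choose a $T$-linearization of the square root $\mathcal L$ of the canonical bundle of $G/B$, and let $\partial(f)$ be the direct image of $f\otimes\mathcal L$. The bundle $\mathcal L$ has degree $-1$ on the fibers of each $\mathbb P^1$-bundle $G/B\to G/P_{\{\alpha\}}$. In both theories, the pairing $\partial(fg)$ is perfect, and the projection formula gives
\begin{equation}\label{eq:kill}
\partial(E_{\{\alpha\}})=0\qquad\text{for every }\alpha\in\Pi.
\end{equation}
Let $\zeta_w$, $w\in W$, be the basis of $E$ dual to the $\xi_w$ under this pairing.

\begin{Lemma}\label{lem:flag}
The $\zeta_w$ with $J\subseteq D(w)$ form an $S$-basis of $E_J$.
\end{Lemma}

\begin{proof}
The description of $E_J$ in the basis $\xi_w$ shows that $E_J=\bigcap_{\alpha\in J}E_{\{\alpha\}}$. So we may assume that $J=\{\alpha\}$. The $\zeta_w$ with $\alpha\in D(w)$ form a basis of the orthogonal complement $E_J^\perp$. Since $E_J$ is a subring, \eqref{eq:kill} gives $E_J\subseteq E_J^\perp$. Both modules have rank $|W|/2$, and $E/E_J$ is torsion-free. Hence $E_J=E_J^\perp$.
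\end{proof}

\section{Duality and vanishing for Coulomb branches}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:lift}
We prove a slightly more general statement, which also applies to partial resolutions. Let $(\B,\I,\Xi)$ be one of the triples
\[
(\A,\ \A,\ \Pi)\qquad\text{or}\qquad\Big(\bigoplus_{d\ge0}\A_d,\ \ \bigoplus_{d>0}\A_d,\ \ \Pi\cup\{\nu\}\Big).
\]
In the second case $\Xi$ is linearly independent, because $\nu$ is nonzero and $W$-invariant. We use the notation of Section \ref{ss:cones} for this set $\Xi$. By Proposition \ref{prop:gr}, $\gr\B$ contains $S\otimes\Z[C]$. Choose any lifts $\Theta_i\in F_m\B$ of the elements $\theta_i$, and let $P=S\otimes Q$ act on $\B$ through $t_i\mapsto\Theta_i$.

\begin{Theorem}\label{thm:pair}
The $P$-modules $\B$ and $\I$ are free of finite rank. There is a $P$-linear map $\tau:\I\to P$ such that $(a,b)\mapsto\tau(ab)$ is a perfect pairing $\B\times\I\to P$. The same holds for $\gr\B$ and $\gr\I$.
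\end{Theorem}

\begin{proof}
We begin with the associated graded modules. Let $\lambda$ be dominant. Then $\xi_w$ belongs to the basis of $E_\lambda$ exactly when $\langle\alpha,\lambda\rangle>0$ for all $\alpha\in D(w)$. By Lemma \ref{lem:flag}, $\zeta_w$ belongs to the other basis of $E_\lambda$ exactly when $\langle\alpha,\lambda\rangle>0$ for all $\alpha\in\Pi\setminus D(w)$. So Proposition \ref{prop:gr} gives decompositions of $S\otimes\Z[C]$-modules
\begin{equation}\label{eq:decomp}
\gr\B=\bigoplus_{w\in W}S\xi_w\otimes I_{D(w)},\qquad
\gr\I=\bigoplus_{w\in W}S\zeta_w\otimes I_{\Xi\setminus D(w)}.
\end{equation}
By Lemma \ref{lem:shell}, both are graded free $P$-modules of finite rank.

By \eqref{eq:kill}, the map $\partial\otimes1$ kills $E_\lambda x^\lambda$ whenever $\lambda$ lies on a wall of the dominant chamber. It therefore sends $\gr\I$ to $S\otimes I_\Xi$. Composing with $\tr$, we obtain a $P$-linear map
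\[
\bar\tau:\gr\I\longrightarrow P
\]
of degree $-nm$. Since $\partial(\xi_w\zeta_{w'})=\delta_{ww'}$, the pairing $\bar\tau(ab)$ between the modules \eqref{eq:decomp} is the direct sum over $w$ of the pairings of Proposition \ref{prop:cones}, tensored with $S$. Hence it is perfect.

Now choose a homogeneous basis $\bar a_i$ of $\gr\B$, with degrees $d_i$. The dual basis $\bar b_i$ of $\gr\I$ is homogeneous, with degrees $nm-d_i$. Lift these elements to $a_i\in F_{d_i}\B$ and $b_i\in F_{nm-d_i}\I$. The filtration is exhaustive and bounded below, so the lifts are $P$-bases of $\B$ and $\I$, and
\[
F_j\I=\bigoplus_iP_{\le j-nm+d_i}\,b_i.
\]
Define a $P$-linear map $\tau:\I\to P$ by $\tau(b_i)=\bar\tau(\bar b_i)$. It sends $F_j\I$ to $P_{\le j-nm}$ and induces $\bar\tau$ on associated graded modules. Thus $\tau(a_ib_j)$ has degree at most $d_i-d_j$, and its component of that degree is $\delta_{ij}$. In particular, $\tau(a_ib_j)=0$ if $d_i<d_j$, and $\tau(a_ib_j)=\delta_{ij}$ if $d_i=d_j$. The matrix $(\tau(a_ib_j))$ is therefore unitriangular.
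\end{proof}

The first case of Theorem \ref{thm:pair} is Theorem \ref{thm:main}. The $\Theta_i$ are algebraically independent over $S$ because $\A$ is a nonzero free $P$-module.

\begin{proof}[Proof of Corollaries \ref{cor:T} and \ref{cor:G}]
Let $S'$ be an $S$-algebra which is a Gorenstein ring, and put $P'=P\otimes_SS'$. The ring $P'$ is Gorenstein. By Theorem \ref{thm:pair}, $\B\otimes_SS'$ is finite and free over $P'$, and
\begin{equation}\label{eq:omega}
\I\otimes_SS'\;\cong\;\Hom_{P'}(\B\otimes_SS',\,P')
\end{equation}
as modules over $\B\otimes_SS'$. So this ring is Cohen--Macaulay, and \eqref{eq:omega} is a canonical module for it \cite[Theorem 3.3.7]{BH}. For $\B=\I=\A$, the canonical module is free, and $\A\otimes_SS'$ is Gorenstein. Taking for $S'$ a residue field of $S$, the ring $S$ itself, or $S\otimes k$, we obtain Corollary \ref{cor:T}.

By \eqref{eq:kunneth}, the $2n$-dimensional ring $\A\otimes k$ is free of rank $|W|$ over $\A_G\otimes k$. Every fiber of $\Spec\A_G\to\Spec R$ becomes a fiber of $\Spec\A\to\Spec S$ after an extension of the ground field. The Gorenstein property descends along faithfully flat maps, so Corollary \ref{cor:G} follows.
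\end{proof}

\subsection{Proof of Theorem \ref{thm:van}}
We now take $\B=\bigoplus_{d\ge0}\A_d$ and $\Xi=\Pi\cup\{\nu\}$. In this subsection, a subscript $d$ refers to the grading defined by $\nu$, and $H^i_+$ denotes local cohomology with respect to the ideal of elements of positive $\nu$-degree. If $A\to A'$ is a finite homomorphism of nonnegatively graded noetherian rings, then $A_+A'$ and $A'_+$ have the same radical. So $H^i_+$ of an $A'$-module may be computed over either ring.

\begin{Lemma}\label{lem:lc}
We have $H^i_+(\B)_d=0$ for all $i\ge0$ and $d\ge0$.
\end{Lemma}

\begin{proof}
We first prove this for $\gr\B$. By \eqref{eq:decomp} and Lemma \ref{lem:shell}, it suffices to treat the modules $M_\sigma$, for a vector $q$ chosen with $D=D(w)$. Since $\nu\notin D(w)$, we have $\nu(q)>0$.

Let $v_1,\dots,v_n$ be the marked vectors of $\sigma$, and put $K=\{i:\nu(v_i)>0\}$. For $i\notin K$ we have $\nu(v_i)=0$. The module $M_\sigma$ is free over $\Z[x^{v_1},\dots,x^{v_n}]$, with generators $x^b$ for $b=\sum a_iv_i\in\Bx^q_\sigma$. Its local cohomology is therefore spanned by monomials with exponents $b+\sum n_iv_i$, where $n_i\le-1$ for $i\in K$ and $n_i\ge0$ for $i\notin K$. The $\nu$-degree of such a monomial is
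\[
\sum_{i\in K}(a_i+n_i)\,\nu(v_i).
\]
Each summand is at most $0$, because $a_i\le1$. Since $\nu(q)=\sum_{i\in K}q_i\nu(v_i)$ is positive, some $i\in K$ has $q_i>0$. For this $i$ we have $a_i<1$, and the corresponding summand is negative. Thus $H^i_+(\gr\B)_d=0$ for $d\ge0$.

Next consider the Rees algebra $\cZ=\bigoplus_{j\ge0}(F_j\B)u^j$. It is graded both by $\nu$ and by $j$. It is finitely generated over $S$, since $\cZ/u\cZ=\gr\B$ is. Fix $d\ge0$ and put $H=H^i_+(\cZ)_d$. The long exact sequence attached to multiplication by $u$ on $\cZ$ shows that $uH=H$. By Serre's finiteness theorem, $H$ is finitely generated over the part of $\cZ$ of $\nu$-degree zero. So its grading by $j$ is bounded below, and $H=0$. Since $\cZ[u^{-1}]=\B[u,u^{-1}]$, the lemma follows by inverting $u$.
\end{proof}

Choose finitely many homogeneous generators of the ideal $\bigoplus_{d>0}\A_d$ of $\B$. For $d\ge0$, consider the part of degree $d$ of the associated augmented \v Cech complex. It is a bounded complex of flat $S$-modules, and it is exact by Lemma \ref{lem:lc}. It therefore remains exact after tensoring with any $S'$. The resulting complex is the \v Cech complex of $\cO(d)$ on $\M^\nu_{S'}$, augmented by $\A_d\otimes_SS'$. This proves part (i).

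For part (ii), flatness holds because $\B$ is free over $S$. Choose $s>0$ such that the Veronese ring $\B'=\bigoplus_{d\ge0}\A_{sd}$ is generated over $\A_0$ by $\A_s$. Its associated graded ring is given by Proposition \ref{prop:gr}, with $\lambda$ restricted to lie in $C$ and in the finite index sublattice $Y'=\{\lambda\in Y:\langle\nu,\lambda\rangle\in s\Z\}$. After multiplying $m$ by $s$, the marked vectors lie in $Y'$. The arguments of Sections \ref{ss:cones} and \ref{ss:lift} then apply without change to $\B'$, with $Y'$ in place of $Y$.

Let $S'$ be a residue field of $S$. By \eqref{eq:omega}, the ring $\B'\otimes_SS'$ is Cohen--Macaulay, and its irrelevant ideal is a canonical module. So its spectrum is Gorenstein away from the zero locus of that ideal. This open set is a $\mathbb G_m$-torsor over $\M^\nu_{S'}$, and hence $\M^\nu_{S'}$ is Gorenstein.

Finally, exactness of the \v Cech complexes, flatness, and the Gorenstein property of the fibers all descend along the faithfully flat map $R\to S_\Lambda$. By \eqref{eq:kunneth}, this gives the statements for $\A_G$. \qed

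\subsection{Proof of Corollary \ref{cor:split}}
Filter $\A_G$ by the subsets $Z_j$. We have $h^G(G/P_\lambda)=S^{W_\lambda}$, so \eqref{eq:kunneth} and Proposition \ref{prop:gr} give
\[
\gr\A_G=\bigoplus_{\lambda\in Y^+}S^{W_\lambda}x^\lambda\;\subseteq\;S\otimes\Z[\Sigma],\qquad S\otimes_R\gr\A_G=\gr\A.
\]
By Theorem \ref{thm:pair} and faithfully flat descent, $\gr\A_G\otimes k$ is Gorenstein.

Under our hypotheses, $S$ is the monoid ring of $\mathbb N^n$ or of $X$, and $W$ permutes its monomials. Hence $S^{W_\lambda}\otimes k=(S\otimes k)^{W_\lambda}$. Let $\psi$ be the standard Frobenius splitting of $S\otimes k$, which takes the $p$-th root of a monomial if it is a $p$-th power and kills it otherwise. It commutes with $W$. Following \cite[\S3]{Web1}, consider the map
\[
fx^\lambda\longmapsto
\begin{cases}
\psi(f)\,x^{\lambda/p}&\text{if }\lambda\in pY,\\
0&\text{otherwise.}
\end{cases}
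\]
This is a Frobenius splitting of $S\otimes k[\Sigma]$. It preserves $\gr\A_G\otimes k$, since $W_{\lambda/p}=W_\lambda$.

Let $\cZ=\bigoplus_{j\ge0}(F_j\A_G\otimes k)u^j$. This is a finitely generated graded $k$-algebra, and $\cZ/u\cZ$ is Gorenstein and $F$-pure. By Fedder's theorem \cite[Theorem 3.4]{Fed}, a Gorenstein local ring is $F$-pure if its quotient by a nonzerodivisor in the maximal ideal is $F$-pure. So $\cZ$ is $F$-pure at every point where $u=0$.

The locus where $\cZ$ is not $F$-pure is the support of the cokernel of the map $\Hom_\cZ(\mathrm{Fr}_*\cZ,\cZ)\to\cZ$ given by evaluation at $1$. It is closed and stable under the action of $k^*$ defined by the grading. Every orbit of this action has a limit point at which $u=0$, so the locus is empty. Thus $\cZ$ is Frobenius split. So are its localization $(\A_G\otimes k)[u,u^{-1}]$ and the direct summand $\A_G\otimes k$ of the latter. \qed

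\end{document}
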